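\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sL}{\mathscr{L}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}

\title{\Large\bfseries Stably Irrational Complete Intersections\\ of Every Dimension over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

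\begin{document}
\maketitle

\begin{abstract}
We write down geometrically stably irrational smooth complete intersections over $\Q$, and over $\F_p(t)$ for odd $p$, in every dimension at least three. The construction covers every multidegree with $\sum(d_i-1)\geq 4$ that does not consist of quadrics alone, in particular $(3,3)$ and $(2,2,3)$. We specialize to a bundle of affine cubics over an elliptic curve and show that its generic fibre has no decomposition of the diagonal.
\end{abstract}

\section{Introduction}
Smooth complete intersections of small degree are the basic test cases for the rationality problem. Besides rationality one studies two weaker properties. A variety $X$ is \emph{stably rational} if $X\times\P^m$ is rational for some $m$, and \emph{retract rational} if the identity of a dense open subset of $X$ factors through an open subset of an affine space. The first property implies the second.

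Voisin \cite{Voi15} and Colliot-Th\'el\`ene and Pirutka \cite{CTP16} showed how to disprove both by specializing a decomposition of the diagonal. Totaro \cite{Tot16} and Schreieder \cite{Sch19} applied the method to hypersurfaces and obtained examples over $\Q$. Nicaise and Ottem \cite{NO22} treated many very general complete intersections with the motivic volume, among them fourfolds of type $(2,3)$, and Skauli \cite{Ska21} then found such a fourfold over $\Q$. Further complete intersections are treated in \cite{CL17,LS23,LZ25}. For a fixed multidegree, each of these results reaches only finitely many dimensions. Hotchkiss \cite{Hot26} recently removed this restriction for very general hypersurfaces of degree at least five, and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ26} did so for quartics. Their theorems are stated over uncountable fields and need an equation of degree at least four.

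The aim of this paper is to give examples over $\Q$ in all dimensions, including examples cut out by quadrics and cubics. The simplest is the following.

\begin{theorem}\label{thm:explicit}
Let $n\geq 3$, and let $p$ and $q$ be distinct odd primes with $q>n+2$. Define $X\subset\P^{n+2}_\Q$ by
\begin{align*}
p\sum_{i=0}^{n+2}x_i^3+q\,(x_0x_{n+2}^2-x_{n+1}^3+x_0^2x_{n+1})&=0,\\
p\sum_{i=0}^{n+2}i\,x_i^3+q\,(x_0^2x_{n+2}+x_0x_1^2+x_1x_2^2+\dots+x_{n-1}x_n^2)&=0.
\end{align*}
Then $X$ is a smooth $n$-fold that is not geometrically retract rational. In particular it is not geometrically stably rational.
\end{theorem}

It is a special case of the main result.

\begin{theorem}\label{thm:main}
Let $K$ be a field with a discrete valuation whose residue characteristic is not $2$, for example $\Q$, or $\F_p(t)$ with $p$ odd. Let $n\geq3$, and let $d_1,\dots,d_c\geq2$ be integers, not all equal to $2$, such that
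\[\sum_{i=1}^c(d_i-1)\geq4.\]
Then there is a smooth complete intersection over $K$, of dimension $n$ and multidegree $(d_1,\dots,d_c)$, that is not geometrically retract rational.
\end{theorem}

In fact the conclusion holds for every smooth member of an explicit congruence class, see Theorem~\ref{thm:congruence}. Over $\Q$ one can use a class modulo $27$. The conclusion therefore holds for a positive proportion of all systems of equations with integer coefficients, ordered by height.

The theorem leaves out the multidegrees $(2,\dots,2)$, $(4)$, $(3)$ and $(2,3)$. Intersections of a fixed number of quadrics are geometrically rational in large dimension, and very general quartics are covered by \cite{BBPZ26}. We do not settle the geometric question for cubics or for type $(2,3)$, and for the latter we only obtain a statement over the ground field.

\begin{theorem}\label{thm:23}
Let $K$ be as in Theorem~\ref{thm:main}. For every $n\geq2$ there is a smooth $(2,3)$-complete intersection of dimension $n$ over $K$ that has a $K$-point and is not retract rational over $K$.
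\end{theorem}

The proofs specialize a rational curve rather than a cycle. Our special fibre maps to an elliptic curve. A chain of rational curves that starts at its generic point therefore stays in one fibre of this map until it reaches infinity. That fibre is a cubic over the function field of the elliptic curve, and this is where we use the decomposition of the diagonal. We do not decide whether the complete intersections themselves admit such a decomposition.

Section~\ref{sec:prelim} contains the general facts on specialization. In Section~\ref{sec:cubic} we study the cubic that occurs as the fibre. In Section~\ref{sec:example} we construct the complete intersections and prove the three theorems.

\section{Rational curves, zero-cycles and specialization}\label{sec:prelim}

\subsection{R-equivalence}
Let $Y$ be a projective scheme over a field $F$. Two points of $Y(F)$ are \emph{R-equivalent} if they are the ends of a sequence $y_0,\dots,y_s\in Y(F)$ for which there are morphisms $\gamma_i\colon\P^1_F\to Y$ with $\gamma_i(0)=y_{i-1}$ and $\gamma_i(\infty)=y_i$. Such points have the same class in $\CH_0(Y)$. The next lemma is due to Koll\'ar and Madore, see \cite{Kol04}. We recall the argument.

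\begin{lemma}\label{lem:Rspec}
Let $\sO$ be a discrete valuation ring with fraction field $L$ and residue field $F$, and let $\sY$ be a projective $\sO$-scheme. Then R-equivalent points of $\sY(L)$ have R-equivalent reductions in $\sY(F)$.
\end{lemma}
\begin{proof}
A morphism $\P^1_L\to\sY$ extends to a surface $S$ obtained from $\P^1_\sO$ by successively blowing up closed points \cite[Theorem 9.2.7]{Liu02}. The sections $0$ and $\infty$ lift to $S$. So it suffices to show that all $F$-points of the special fibre of $S$ are R-equivalent. This holds for $\P^1_\sO$, and it is preserved by each blow-up. Indeed, nonconstant maps from $\P^1_F$ lift to the blow-up, and the fibre over an $F$-point is a point or $\P^1_F$.
\end{proof}

\subsection{Decomposition of the diagonal modulo two}
For an integral variety $X$ over a field $K$, we write $\delta_X\in X(K(X))$ for the generic point.

\begin{definition}
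Let $X$ be a smooth projective geometrically integral variety over $K$, and let $F=K(X)$. We define $A(X)$ to be the quotient of $\CH_0(X_F)/2$ by the image of $\CH_0(X)$.
\end{definition}

If $X$ has a decomposition of the diagonal, then $\delta_X=0$ in $A(X)$. The vanishing of $\delta_X$ in $A(X)$ is preserved by extensions of $K$.

Let $n=\dim X$. For $\Gamma\in\CH_n(X\times X)$ we denote by $\langle\Gamma\rangle\in A(X)$ the restriction of $\Gamma$ to the generic fibre of the first projection. If $T$ is a projective variety of dimension $n$ with morphisms $a,b\colon T\to X$, we put $\langle a,b\rangle=\langle(a,b)_*[T]\rangle$. This class is zero if $a$ is not dominant. Otherwise it is the pushforward to $X_F$ of the point $b\in X(K(T))$, where $K(T)$ is viewed as a finite extension of $F$ through $a$. In particular $\langle a,a\rangle=\deg(a)\,\delta_X$.

\subsection{Specialization of affine models}
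We will only control an affine piece of the special fibre, and the following statement requires no more.

\begin{proposition}\label{prop:spec}
Let $R$ be a discrete valuation ring with fraction field $K$ and residue field $\kappa$. Let $\sU\subset\A^{n+c}_R$ be defined by $c$ equations. Assume that the special fibre $U$ is integral of dimension $n$, and that $\sU_K$ is integral and retract rational over $K$. Let $\overline U$ be the special fibre of the closure $\overline\sU\subset\P^{n+c}_R$, and let $F=\kappa(U)$. Then $\delta_U$ is R-equivalent in $\overline U(F)$ to a point of $\overline U(\kappa)$.
\end{proposition}
\begin{proof}
Let $\sO$ be the local ring of $\sU$ at the generic point of $U$. Since $U$ is reduced, the maximal ideal of $\sO$ is generated by a uniformizer of $R$. Moreover $\dim\sO\geq1$, because $\sO$ is the quotient of a local ring of dimension $c+1$ by $c$ elements. So $\sO$ is a discrete valuation ring, with fraction field $L=K(\sU_K)$ and residue field $F$.

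Choose a dense open $V\subset\sU_K$, an open $W\subset\A^M_K$ and morphisms $i\colon V\to W$ and $r\colon W\to V$ with $ri=\mathrm{id}$. As $K$ is infinite, there is a point $w\in W(K)$. Applying $r$ to the line through $i(\delta_V)$ and $w$ shows that $\delta_V$ and $r(w)$ are R-equivalent in $\overline\sU(L)$. The first point reduces to $\delta_U$, and the second to a $\kappa$-point. Now apply Lemma~\ref{lem:Rspec}.
\end{proof}

\section{A particular cubic hypersurface}\label{sec:cubic}
Let $K$ be a field of characteristic different from $2$. For $f\in K^*$ and $n\geq0$, put
\[C_n(f)=V(fx_0^3+x_0x_1^2+x_1x_2^2+\dots+x_nx_{n+1}^2)\subset\P^{n+1}_K.\]

\begin{lemma}\label{lem:smooth}
The cubic $C_n(f)$ is smooth.
\end{lemma}
\begin{proof}
Put $m_i=x_{i-1}x_i^2$. At a singular point, applying $x_i\partial_i$ to the equation gives $m_{n+1}=0$ and $2m_i+m_{i+1}=0$ for $1\leq i\leq n$. So all $m_i$ vanish, and then the equation gives $x_0=0$. The partial derivative with respect to $x_i$ now equals $x_{i+1}^2$ for $0\leq i\leq n$. Hence all coordinates vanish.
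\end{proof}

We will show by induction on $n$ that $C_n(f)$ has no decomposition of the diagonal when $f$ is a uniformizer. Cubics over valued fields without such a decomposition were constructed in \cite{CL17} and \cite{CT18}. In large dimension those examples need a residue field that carries large anisotropic forms, whereas ours will be algebraic over a finite field in the main applications.

\subsection{Correspondences on a cubic}
In this subsection $X\subset\P^{n+1}_K$ is any smooth cubic of dimension $n\geq1$ over an infinite field, $h$ is the hyperplane class and $F=K(X)$. Let $F'/F$ be a finite extension and $\ell\subset\P^{n+1}_{F'}$ a line. The class $\ell\cdot X=h^n$ comes from $\CH_0(X)$. This has two consequences.
\begin{itemize}
\item[(a)] If $\ell\not\subset X_{F'}$, the zero-cycle $[\ell\cap X_{F'}]$ pushes forward to zero in $A(X)$.
\item[(b)] If $\ell\subset X_{F'}$, every $x\in\ell(F')$ pushes forward to zero in $A(X)$, since $\ell\cdot X=3x$.
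\end{itemize}
Put $\Theta=\sum_{i+j=n}h^i\times h^j$, and for $\Gamma\in\CH_n(X\times X)$ define
\[o(\Gamma)=\deg\bigl(\Gamma\cdot(\Theta-\Delta_X)\bigr).\]
The next identity is modelled on Voisin's study of symmetric cycles on the square of a complex cubic \cite{Voi17}, which rests on the third-point construction of \cite{GS14}.

\begin{proposition}\label{prop:transpose}
For every $\Gamma\in\CH_n(X\times X)$ we have
$\langle\Gamma\rangle+\langle{}^t\Gamma\rangle=o(\Gamma)\,\delta_X$ in $A(X)$.
\end{proposition}
\begin{proof}
By linearity and Chow's moving lemma \cite[Section 11.4]{Ful98}, we may assume that $\Gamma$ is a subvariety meeting $\Delta_X$ in finitely many points.

We first interpret $o(\Gamma)$. Let $\beta\colon Z\to X\times X$ be the blow-up of the diagonal, with exceptional divisor $E$, and let $h_1,h_2$ be the two pullbacks of $h$. The line joining two points defines a rank two subbundle $S\subset\sO_Z^{n+2}$. It contains $\sO(-h_1)$. Its determinant is $\sO(E-h_1-h_2)$, because the Pl\"ucker coordinates of the line generate the ideal of the diagonal. So the $n$-th Segre class of $S$ is
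\[s_n(S)=\sum_{i+j=n}h_1^i(h_2-E)^j.\]
We have $\beta_*E^k=0$ for $0<k<n$ and $\beta_*(-E)^n=-\Delta_X$. Hence $\beta_*s_n(S)=\Theta-\Delta_X$. By \cite[Corollary 6.7.2]{Ful98}, the strict transform $\widetilde\Gamma$ represents $\beta^*\Gamma$. Therefore $o(\Gamma)=\deg(s_n(S)\cap\widetilde\Gamma)$, which is the degree of the evaluation map $\P(S|_{\widetilde\Gamma})\to\P^{n+1}$.

Suppose that the generic line of this family lies in $X$. Then the evaluation map is not dominant, so $o(\Gamma)=0$. Also $\langle\Gamma\rangle=\langle{}^t\Gamma\rangle=0$ by (b), and we are done.

Otherwise the generic line meets $X$ in a divisor $a_1+a_2+a_3$. Here $a_1,a_2\in X(K(\Gamma))$ are given by the two projections, so $a_3$ is a $K(\Gamma)$-point as well. Choose a projective birational model $T\to\widetilde\Gamma$ on which $a_3$ is a morphism, and put $d_i=\deg(a_i)$. By (a),
\begin{align}
d_1\delta_X+\langle a_1,a_2\rangle+\langle a_1,a_3\rangle&=0,\label{eq:one}\\
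d_2\delta_X+\langle a_2,a_1\rangle+\langle a_2,a_3\rangle&=0.\label{eq:two}
\end{align}

Let $\sL\to T$ be the family of lines and $e\colon\sL\to\P^{n+1}$ the evaluation map. The cycle of the Cartier divisor $e^*X$ is
\[S_1+S_2+S_3+V,\]
where $S_i$ is the section given by $a_i$ and $V$ does not dominate $T$. For dimension reasons each component of $V$ is a union of fibres, and these are lines in $X$. Write $e_*V=m[X]$. The projection formula gives
\[o(\Gamma)=d_1+d_2+d_3+m.\]
By (b), both $\langle(e,a_3)_*V\rangle$ and $\langle(e,e)_*V\rangle=m\delta_X$ are zero.

The class $(e,a_3)_*[e^*X]$ is the restriction to $X\times X$ of the class $(e,a_3)_*[\sL]$ on $\P^{n+1}\times X$. It thus has the form $\sum_j h^j\times\alpha_j$ with $\alpha_j\in\CH_j(X)$, and so it gives zero in $A(X)$. This means that
\begin{equation}
\langle a_1,a_3\rangle+\langle a_2,a_3\rangle+d_3\delta_X=0.\label{eq:three}
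\end{equation}
Adding \eqref{eq:one}, \eqref{eq:two} and \eqref{eq:three} modulo $2$ gives
\[\langle\Gamma\rangle+\langle{}^t\Gamma\rangle=(d_1+d_2+d_3)\delta_X=o(\Gamma)\delta_X.\qedhere\]
\end{proof}

\begin{corollary}\label{cor:section}
Let $H\subset X$ be a smooth hyperplane section. If $\delta_X$ lies in the image of $\CH_0(H_F)\to A(X)$, then $\delta_X=0$ in $A(X)$.
\end{corollary}
\begin{proof}
Taking closures, we find an $n$-cycle $\Gamma$ on $X\times H$ with $\langle\Gamma\rangle=\delta_X$. Its transpose does not dominate the first factor, so Proposition~\ref{prop:transpose} gives $\delta_X=o(\Gamma)\delta_X$. It remains to see that $o(\Gamma)$ is even.

We use rational $l$-adic cohomology over $\overline K$. The class of $3\Delta_X-\Theta$ lies in $H^n_{\mathrm{prim}}(X)\otimes H^n_{\mathrm{prim}}(X)$. Since $H$ is a smooth hypersurface of dimension $n-1$, the group $H^n(H)$ is zero or is spanned by a power of $h$. So primitive classes restrict to zero on $H$. It follows that $\deg(\Gamma\cdot(3\Delta_X-\Theta))=0$, that is, $o(\Gamma)=2\deg(\Gamma\cdot\Delta_X)$.
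\end{proof}

\subsection{Lowering the dimension}
The next lemma intersects cycles with one component of a special fibre, in the manner of Pavic and Schreieder \cite{PS23}. It works because the other component has multiplicity two.

\begin{lemma}\label{lem:step}
Let $R$ be a discrete valuation ring with uniformizer $\pi$, fraction field $K$ and residue field $\kappa$. Let $n\geq2$, and let $g\in R[x_0,\dots,x_n]$ be a cubic form such that
\[W=V(\bar g)\subset\P^n_\kappa\quad\text{and}\quad X=V(g+\pi x_nx_{n+1}^2)\subset\P^{n+1}_K\]
are smooth cubics. Put $H=W\cap V(x_n)$. If $\delta_X=0$ in $A(X)$, then $\delta_W$ lies in the image of $\CH_0(H_{\kappa(W)})\to A(W)$.
\end{lemma}
\begin{proof}
Let $X^\circ$ and $W^\circ$ be the affine charts $x_n=1$, and regard $g$ as a function on $\A^n_R$. Consider the flat $R$-scheme
\[\sY=V(a^2g+\pi b^2)\subset\A^n_R\times\P^1_{[a:b]}.\]
Its generic fibre is $X^\circ$, with $x_{n+1}=b/a$. Its special fibre is $Y_1+2Y_2$, where
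\[Y_1=W^\circ\times\P^1,\qquad Y_2=V(a)\simeq\A^n_\kappa.\]
Both are Cartier divisors: $Y_1$ is defined by $g$ where $b\neq0$, and by $\pi$ where $a\neq0$.

Given a zero-cycle on $X^\circ$, take its closure in $\sY$, intersect with $Y_1$ and push forward to $W^\circ$. We claim that this defines a homomorphism
\[\Psi\colon\CH_0(X^\circ)\to\CH_0(W^\circ)/2.\]
By the localization sequence \cite[Sections 1.8 and 20.1]{Ful98}, it suffices to check that curves in $Y_1$ and in $Y_2$ give zero. For curves in $Y_1$ this follows from $\sO(Y_1)\simeq\sO(-2Y_2)$. For curves in $Y_2$ it follows from $\CH_1(\A^n_\kappa)=0$, which holds because $n\geq2$.

Let $R'$ be the local ring of $\sY$ at the generic point of $Y_1$. It is a discrete valuation ring with uniformizer $\pi$, fraction field $K(X)$ and residue field $\kappa'=\kappa(W)(b/a)$. The same construction over $R'$ gives
\[\Psi'\colon\CH_0(X^\circ_{K(X)})\to\CH_0(W^\circ_{\kappa'})/2,\]
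which is compatible with $\Psi$ by flat base change. The closure of $\delta_X$ is the tautological section of $\sY_{R'}$. It meets the divisor $Y_1$ once, at a point lying over $\delta_W$. Thus $\Psi'(\delta_X)=\delta_W$.

If $\delta_X=0$ in $A(X)$, we conclude that $\delta_W\in\CH_0(W^\circ_{\kappa'})/2$ comes from $\CH_0(W^\circ)$. Chow groups do not change under purely transcendental extensions, so the same holds over $\kappa(W)$. The localization sequence for $H\subset W$ finishes the proof.
\end{proof}

To bring $C_n(f)$ into the shape required by this lemma, we change the valuation.

\begin{lemma}\label{lem:rescale}
Let $R$ be a discrete valuation ring with uniformizer $f$ and residue field $\kappa$, and let $k\geq1$.
\begin{enumerate}
\item[(i)] There is a discrete valuation ring $R'\supset R$ with a uniformizer $\pi$ and a unit $t$ such that $f=t\pi^{2^k}$, and whose residue field is the rational function field $\kappa(t)$.
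\item[(ii)] There are integers $a_0,\dots,a_k\geq0$ such that $a_0=0$, $a_k$ is odd, and $a_{i-1}+2a_i=2^k$ for $1\leq i\leq k$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), localize the domain $R[\pi,t]/(t\pi^{2^k}-f)$ at the ideal $(\pi)$, which is prime with quotient $\kappa[t]$. For (ii), take $a_i=2^{k-i}(2^i-(-1)^i)/3$.
\end{proof}

\begin{theorem}\label{thm:cubic}
Let $R$ be a discrete valuation ring in which $2$ is invertible, with uniformizer $f$ and fraction field $K$. Let $n\geq1$ and $C=C_n(f)$. Then $\delta_C\neq0$ in $A(C)$.
\end{theorem}
\begin{proof}
We use induction on $n$, for all $R$ at once. If $n=1$, then $C$ is an elliptic curve with origin $(0:0:1)$. Hence $A(C)=\End_K(C)/2$, and $\delta_C$ corresponds to the identity. The identity has degree one, so it is not divisible by $2$.

Let $n\geq2$ and suppose that $\delta_C=0$. Take $R'$ and $a_0,\dots,a_n$ from Lemma~\ref{lem:rescale} with $k=n$. As $a_n$ is odd, $a_{n+1}=(2^n+1-a_n)/2$ is an integer. Replace each $x_i$ by $\pi^{a_i}x_i$ and divide by $\pi^{2^n}$. Over the fraction field of $R'$ the equation of $C$ becomes
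\[(tx_0^3+x_0x_1^2+\dots+x_{n-1}x_n^2)+\pi x_nx_{n+1}^2=0.\]
So Lemma~\ref{lem:step} applies, with $W=C_{n-1}(t)$ and $H=C_{n-2}(t)$ over $\kappa(t)$. Both are smooth by Lemma~\ref{lem:smooth}. Corollary~\ref{cor:section} then gives $\delta_W=0$ in $A(W)$. This contradicts the induction hypothesis for the ring $\kappa[t]_{(t)}$.
\end{proof}

\begin{corollary}\label{cor:infinity}
In the situation of Theorem~\ref{thm:cubic}, let $F=K(C)$ and $C_\infty=C\cap V(x_0)$. Then $\delta_C$ is not R-equivalent in $C(F)$ to any point of $C(K)\cup C_\infty(F)$.
\end{corollary}
\begin{proof}
Points of $C(K)$ are zero in $A(C)$. So it suffices to show that every $y\in C_\infty(F)$ is R-equivalent to a $K$-point. The equation of $C_\infty$ is $x_1x_2^2+\dots+x_nx_{n+1}^2=0$. Its open subset $x_2\neq0$ is isomorphic to $\A^{n-1}_K$, which settles the case $x_2(y)\neq0$. The complement is a cone whose vertex is the $K$-point $(0:1:0:\dots:0)$, which settles the other case.
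\end{proof}

\section{Particular complete intersections}\label{sec:example}
From now on $R$ is a discrete valuation ring with uniformizer $u$, fraction field $K$ and residue field $\kappa$ of characteristic different from $2$.

\subsection{Constructing the examples}
Let $n\geq3$, and put
\[e_1=w-r^2,\qquad e_2=s^2-rw+r,\qquad P=s+x_1^2+x_1x_2^2+\dots+x_{n-1}x_n^2.\]
The curve $B=V(e_1,e_2)\subset\A^3_\kappa$ is the affine elliptic curve $s^2=r^3-r$. The function $s$ has a simple zero at the origin. Our special fibre will always be
\begin{equation}\label{eq:U}
U=V(e_1,e_2,P)\subset\A^{n+3}_\kappa.
\end{equation}
It is flat over $B$, and its generic fibre is the chart $x_0=1$ of the cubic $C_{n-1}(s)$ over $\kappa(B)$. In particular $U$ is geometrically integral of dimension $n$.

Let $d_1\leq\dots\leq d_c$ be as in Theorem~\ref{thm:main}. Exactly one of the following cases occurs. In each we define polynomials $g_1,\dots,g_c$ over $R$ in $n+c$ variables, with $\deg g_i\leq d_i$.
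\begin{enumerate}
\item[(A)] $c\geq3$, so that $d_c\geq3$. The variables are $r,s,w,x_1,\dots,x_n$ and $z_i$ for $3\leq i<c$. Put
\[g_1=e_1,\qquad g_2=e_2,\qquad g_i=z_i\quad(3\leq i<c),\qquad g_c=P.\]
\item[(B)] $c=2$ and $d_1\geq3$. The variables are $r,s,x_1,\dots,x_n$. Put
\[g_1=s^2-r^3+r,\qquad g_2=P.\]
\item[(C)] $c=2$, $d_1=2$ and $d_2\geq4$. The variables are $r,s,w,x_2,\dots,x_n$. Put
\[g_1=e_2,\qquad g_2=e_1^2+ue_1x_2^2+u^2\Bigl(s+\sum_{i=3}^{n}x_{i-1}x_i^2\Bigr).\]
\item[(D)] $c=1$ and $d_1\geq5$. The variables are $r,s,w,x_2,\dots,x_{n-1}$. Put
\[g_1=e_1^2+x_{n-1}e_2^2+ue_1x_2^2+u^2\Bigl(s+\sum_{i=3}^{n-1}x_{i-1}x_i^2\Bigr).\]
\end{enumerate}
Let $N=1$ in cases (A) and (B), and $N=3$ in cases (C) and (D).

\begin{definition}
A complete intersection $X=V(G_1,\dots,G_c)\subset\P^{n+c}_K$ of multidegree $(d_1,\dots,d_c)$ is \emph{admissible} if the $G_i$ have coefficients in $R$ and, in the chart $x_0=1$, satisfy $G_i\equiv g_i\pmod{u^N}$.
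\end{definition}

Since $u^NR$ is infinite, the systems of equations satisfying these congruences are Zariski dense among all systems of the given multidegree. Smooth admissible complete intersections therefore exist.

\begin{lemma}\label{lem:model}
Let $X$ be admissible. Then the chart $x_0=1$ of $X$ is the generic fibre of a subscheme $\sU\subset\A^{n+c'}_R$, for some $c'$, that is defined by $c'$ equations and whose special fibre is isomorphic to $U$.
\end{lemma}
\begin{proof}
Write $G_i=g_i+u^NH_i$ in the chart. In cases (A) and (B), take $\sU=V(G_1,\dots,G_c)$. Eliminating the $z_i$ in case (A), or eliminating $w$ from \eqref{eq:U} in case (B), identifies the special fibre with $U$.

In the other two cases we rescale directions normal to a subvariety, a device also used in \cite{BBPZ26}. In case (C), the polynomial $g_2$ is obtained from $u^2P$ by substituting $x_1=e_1/u$. So we take
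\[\sU=V(e_1-ux_1,\ e_2+u^3H_1,\ P+uH_2)\subset\A^{n+3}_R.\]
In case (D), the polynomial $g_1$ is obtained from $u^2P$ by substituting $x_1=e_1/u$ and $x_n=e_2/u$. So we take
\[\sU=V(e_1-ux_1,\ e_2-ux_n,\ P+uH_1)\subset\A^{n+3}_R.\]
Both systems reduce to \eqref{eq:U}.
\end{proof}

\subsection{Proving irrationality}
The results of the two previous sections combine into the following criterion.

\begin{proposition}\label{prop:criterion}
Let $\sU\subset\A^{n+c}_R$ be defined by $c$ equations, with integral generic fibre and with integral special fibre $U$ of dimension $n$. Let $B$ be either $\Spec\kappa$ or a dense open subset of an elliptic curve over $\kappa$. Suppose that there is a morphism $U\to B$ whose generic fibre is $C\setminus C_\infty$. Here $C=C_m(f)$ with $m\geq1$, and $f$ is a uniformizer for a discrete valuation of $\kappa(B)$ whose residue characteristic is not $2$. Then $\sU_K$ is not retract rational over $K$.
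\end{proposition}
\begin{proof}
Let $F=\kappa(U)$, which is also the function field of $C$. Let $b\in B(F)$ be the image of $\delta_U$, and let $\Sigma\subset U(F)$ be the set of points lying over $b$. Then $\Sigma=(C\setminus C_\infty)(F)$, and $\delta_U$ corresponds to $\delta_C$.

Suppose that $\sU_K$ is retract rational. Proposition~\ref{prop:spec} gives points $y_0,\dots,y_k$ of $\overline U(F)$, with $y_0=\delta_U$ and $y_k\in\overline U(\kappa)$, and morphisms $\gamma_i\colon\P^1_F\to\overline U$ with $\gamma_i(0)=y_{i-1}$ and $\gamma_i(\infty)=y_i$. We show by induction that each $y_i$ lies in $\Sigma$ and is R-equivalent to $\delta_C$ in $C(F)$.

Assume this for $y_{i-1}$. Since $U$ is open in $\overline U$, the set $\gamma_i^{-1}(U)$ is an open neighbourhood of $0$. Its map to $B$ is constant, because $B$ is a point or has genus one, and the constant value is $b$. So on this neighbourhood $\gamma_i$ factors through $C\setminus C_\infty$. It extends from there to a morphism $\gamma_i'\colon\P^1_F\to C$. The point $\gamma_i'(\infty)$ is R-equivalent to $\delta_C$, so by Corollary~\ref{cor:infinity} it does not lie on $C_\infty$. As $\overline U$ is separated, we get $y_i=\gamma_i'(\infty)\in\Sigma$. This completes the induction.

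The point $y_k$ is defined over $\kappa$, so it gives a $\kappa(B)$-point of $C$ that is R-equivalent to $\delta_C$. This contradicts Corollary~\ref{cor:infinity}.
\end{proof}

When $B$ is a curve and the valuation is given by a point of $B$, the hypotheses survive every finite extension of $K$. This gives the precise form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:congruence}
A smooth admissible complete intersection $X$ is not geometrically retract rational.
\end{theorem}
\begin{proof}
Otherwise $X$ is retract rational over a finite extension $K'$ of $K$. By the Krull--Akizuki theorem there is a discrete valuation ring $R'$ with fraction field $K'$ that dominates $R$. Let $\kappa'$ be its residue field, and base change the model $\sU$ of Lemma~\ref{lem:model} to $R'$.

The generic fibre is an open subset of the integral variety $X_{K'}$, and the special fibre is $U_{\kappa'}$. The function $s$ still has a simple zero at the origin of $B_{\kappa'}$. So Proposition~\ref{prop:criterion} applies with $C=C_{n-1}(s)$, and we have a contradiction.
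\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
As in \cite{Ska21}, one prime gives smoothness and the other gives irrationality. Modulo $q$ the equations are $\sum x_i^3=\sum i\,x_i^3=0$. Suppose that the Jacobian matrix has rank less than two at a solution. Then there is $(\lambda,\mu)\neq(0,0)$ with $(\lambda+\mu i)x_i^2=0$ for all $i$. The integers $0,\dots,n+2$ are distinct modulo $q$, so only one coordinate is nonzero. This contradicts the first equation. By properness the Jacobian matrix also has rank two everywhere on $X$, so $X$ is a smooth complete intersection.

Now take $R=\Z_{(p)}$ and divide both equations by the unit $q$. With $r=x_{n+1}$ and $s=x_{n+2}$, we see that $X$ is admissible as in case (B). So Theorem~\ref{thm:congruence} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:23}]
In the affine coordinates $z,x_1,\dots,x_{n+1}$, consider the equations
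\[z+u^2H_1=0,\qquad u+x_1^2+x_1x_2^2+\dots+x_nx_{n+1}^2+u^2H_2=0,\]
where $H_1$ and $H_2$ have coefficients in $R$ and degrees at most $2$ and $3$. We require $H_1$ and $H_2$ to vanish at the point with $x_n=-u$, $x_{n+1}=1$ and all other coordinates zero. These systems are Zariski dense among the systems of type $(2,3)$ through that point. So one of them defines a smooth complete intersection $X\subset\P^{n+2}_K$ with a $K$-point.

Take $R'$ and $a_0,\dots,a_{n+1}$ from Lemma~\ref{lem:rescale} with $f=u$ and $k=n+1$. Replace $x_i$ by $\pi^{a_i}x_i$ and divide the second equation by $\pi^{2^{n+1}}$. We obtain an affine model over $R'$ whose special fibre is
\[z=0,\qquad t+x_1^2+x_1x_2^2+\dots+x_nx_{n+1}^2=0\]
over $\kappa(t)$. This is the chart $x_0=1$ of $C_n(t)$. By Proposition~\ref{prop:criterion} with $B=\Spec\kappa(t)$, the variety $X$ is not retract rational over the fraction field of $R'$. Hence it is not retract rational over $K$.
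\end{proof}

\end{document}
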